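\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{conditions}[thm]{Conditions}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{G_{\R}}
\newcommand{\gr}{\mathfrak g_{\R}}
\newcommand{\gc}{\mathfrak g_{\C}}
\newcommand{\F}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\K}{{\cal K}}
\newcommand{\A}{{\cal A}}
\newcommand{\db}{\bar\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{R{\cal H}om}
\newcommand{\im}{\operatorname{Im}}
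\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent {\it Proof. }}
\newcommand{\qed}{\nopagebreak $\qquad$ $\square$ \vskip5pt}
\newcommand{\separate}{\vskip5pt}

\begin{document}

\title{\bf Integrals over Characteristic Cycles and a Riemann-Roch Theorem
for Arbitrary Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a real Lie group $\G$ act holomorphically on a complex manifold $M$ of
dimension $n$ and on a vector bundle $E$. Let $\F$ be an equivariant
constructible complex with compact support such that the moment map $\mu$ is
proper on its microsupport. We prove that the Dolbeault cohomology of $E$ with
coefficients in $\F$ has a distribution character $\Theta$, and that near the
identity
$$
\Theta(\exp X) = \frac1{(-2\pi i)^n}\int_{Ch(\F)}
e^{\mu(X)+\sigma}\wedge \Td(M,X)\wedge\ch(E,X),
$$
where $Ch(\F)$ is the characteristic cycle (Theorem \ref{main}).
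The group need not be compact, reductive or algebraic, and the cohomology need
not be Hausdorff. Formulas of this kind were known for compact groups and,
through representation theory, for reductive groups.
We also obtain a fixed point formula for $\Theta$ on the whole group, and we
show that the Duistermaat-Heckman measures of characteristic cycles are
semiclassical limits of characters.
\end{abstract}

\noindent {\bf Keywords:} equivariant index theorem, non-compact group actions,
characteristic cycles of sheaves, Kirillov's character formula.

\tableofcontents

\section{Introduction}

Let a compact Lie group act holomorphically on a compact complex manifold $M$
and on a vector bundle $E$. N.~Berline and M.~Vergne \cite{BV1} wrote the
character of $\sum(-1)^qH^q(M,{\cal O}(E))$, near the identity, as the integral
of an equivariant form over $M$. On a flag variety this is Kirillov's
character formula.

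To reach infinite-dimensional representations of a non-compact group one takes
the cohomology of invariant subsets of $M$ or, more generally, cohomology with
coefficients in an equivariant constructible sheaf $\F$. For a reductive group
acting on its flag variety, W.~Schmid and K.~Vilonen \cite{SchV}, building on
work of W.~Rossmann \cite{Ro}, showed that Kirillov's formula survives if $M$
is replaced by the characteristic cycle $Ch(\F)\subset T^*M$.
Following a question of Schmid \cite{Sch}, M.~Libine \cite{L1} studied such
integrals on projective manifolds and localized them at regular elements.
In \cite{L2} he deduced an integral formula for the characters of the
representations constructed by M.~Kashiwara and Schmid \cite{KaSchm}.
In these works the group is reductive, and the link between the integral and
the trace comes from representation theory on the flag variety.

In this article we prove the general index theorem which these formulas
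suggest. The group is any Lie group, $M$ is any complex manifold, and nothing
is assumed about fixed points. We require only that $\F$ have compact support
and that the moment map be proper on its microsupport.
The main result (Theorem \ref{main}) says that the cohomology then has a
character, and that this character is the integral over $Ch(\F)$ of the
equivariant Todd form times the equivariant Chern character. The formula holds
on a full neighborhood of the identity, singular elements included. This
matters because outside the flag variety the character need not be a function:
it can be concentrated at the identity (Example \ref{disc}).

For compact groups, the index of a transversally elliptic operator \cite{A} was
computed by Berline, Vergne and P.-E.~Paradan \cite{BV2,PV}. Without a group,
constructible coefficients are covered by the index theorem for elliptic pairs
\cite{SS,BNT}. The closest work on non-compact groups is that of S.~Guillermou
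\cite{Gu2}. He attaches a hyperfunction on the group to a transversally
elliptic pair, consisting of a ${\cal D}$-module and a constructible sheaf. He
identifies it with a character when the group is compact and when a semisimple
group acts on its flag variety. Our hypothesis is his transversality condition
for the ${\cal D}$-module induced from a vector bundle. In this case we obtain
both the interpretation as a trace and the Riemann-Roch formula, for all Lie
groups. We do not treat other ${\cal D}$-modules, or the twisted sheaves needed
in \cite{SchV} for non-integral infinitesimal characters.

The proof has four parts. First we show that a test function on the group acts
on cohomology as an operator with smooth kernel. Its trace is the pairing of a
topological class $c(\F)$ with a holomorphic Lefschetz class (Proposition
\ref{trace}). The idea of such a pairing goes back to \cite{Ka,SS,Gu2}; the
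Whitney functor of Kashiwara and P.~Schapira \cite{KS2} lets us realize it by an
actual kernel. Next we express $c(\F)$ through $Ch(\F)$. Then we compute the
Lefschetz class on the space of all jets of vector fields, where the fixed point
set is smooth. There the Todd form appears as the Jacobian of the exponential
map, a point of view developed in \cite{Ma,KP}. Finally, a deformation of
cycles turns the pairing into the integral.

\separate

Throughout, $n=\dim_{\C}M\ge1$ and $m$ is the dimension of the group.
The symbol $\pm$ in front of a class or an integral stands for a sign which
depends only on $n$ and $m$. These signs are determined at the end by an example.

\section{Equivariant Forms without Invariant Connections} \label{forms}

Let $\G$ be a Lie group acting real analytically on $M$ by biholomorphic maps.
Let $\gr$ be its Lie algebra and $\gc=\gr\otimes\C$. Our notation follows
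\cite{L1}. For $X\in\gr$, the holomorphic vector field $X_M$ acts on
holomorphic functions by $X_Mf(z)=\frac d{dt}f(\exp(-tX)z)|_{t=0}$, and we
extend $X\mapsto X_M$ linearly to $\gc$. On the holomorphic cotangent bundle we
have the form $\sigma=\sum d\xi_j\wedge dz_j$ and the moment map
$$
\mu:T^*M\to\gc^*,\qquad
\mu(X)(\zeta)=\langle\mu(\zeta),X\rangle=-\langle\zeta,X_M\rangle .
$$
We write $\iota$ for contraction with $X_M$ or with its holomorphic lift to
$T^*M$. For fixed $X$ we have $\iota\sigma=d\mu(X)$.

Let $E$ be an equivariant holomorphic vector bundle, and let $L_X$ be the action
of $X$ on its holomorphic sections. In general $E$ has no invariant connection.
We take the Chern connection $\nabla$ of any Hermitian metric and set,
following R.~Bott \cite{B},
$$
R_E(X)=\nabla^2+L_X-\nabla_{X_M}.
$$
In a holomorphic frame, $\nabla=d+A$ and $L_X=X_M+l$ with $l$ holomorphic, so
\begin{equation}\label{frame}
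R_E(X)=l+(\db-\iota)A .
\end{equation}
Hence the forms
$$
\ch(E,X)=\tr e^{R_E(X)},\qquad
\Td(M,X)=\det\frac{R_{TM}(X)}{1-e^{-R_{TM}(X)}}
$$
are annihilated by $\db-\iota$. Over a compact subset of $M$ the second one is
defined for small $X$. We put
$$
\alpha(X)=\Td(M,X)\wedge\ch(E,X).
$$

By a {\em relative form} of bidegree $(p,q)$ on a complex manifold lying over
$M$ we mean a $(0,q)$-form with values in the pullback of
$\bigwedge^pT^*M$. Let $\gamma=\sum\gamma_p$ be a relative form on an open
subset of $\gc\times M$, decomposed according to $p$. We define a form on the
corresponding part of $\gc\times T^*M$ by
$$
I(\gamma)=e^{\mu(X)}\sum_p\frac{\sigma^{n-p}}{(n-p)!}\wedge\gamma_p .
$$
For instance, $I(\alpha)$ is the component of degree $2n$ of
$e^{\mu(X)+\sigma}\wedge\alpha(X)$.

\begin{lem}\label{closed}
Modulo the holomorphic differentials $dX_1,\dots,dX_m$ of the coordinates on
$\gc$, we have $dI(\gamma)=I((\db-\iota)\gamma)$.
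\end{lem}

\pf
The form $\sigma^{n-p}\wedge\gamma_p$ contains every $dz_j$, so only
$d\mu(X)$ and $\db\gamma_p$ contribute to the differential. Contracting the
identity $\sigma^{n-p+1}\wedge\gamma_p=0$ gives
$$
d\mu(X)\wedge\frac{\sigma^{n-p}}{(n-p)!}\wedge\gamma_p
=-\frac{\sigma^{n-p+1}}{(n-p+1)!}\wedge\iota\gamma_p .\qquad\square
$$

\section{Whitney Cohomology and Characteristic Cycles} \label{whitney}

Constructible sheaves are sheaves of complex vector spaces, constructible in the
subanalytic sense. The bounded constructible derived category is the derived
category of such sheaves (\cite{KS1}, Theorem 8.4.5). We write $\C_Y$ for the
constant sheaf on a locally closed set $Y$, extended by zero.

On a real analytic manifold, Kashiwara and Schapira \cite{KS2} construct an
{\em exact} functor $\cG\mapsto W(\cG)=\cG\overset{w}{\otimes}{\cal C}^\infty$
from constructible sheaves to modules over smooth differential operators. If $U$
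is open and subanalytic, $W(\C_U)$ consists of the smooth functions which are
{\em flat} (vanish to infinite order) outside $U$. If $Y$ is closed and
subanalytic, $W(\C_Y)$ consists of smooth functions modulo those flat on $Y$.
Global sections of $W(\cG)$ form a Fr\'echet space. There is a natural map
$\cG\otimes{\cal C}^\infty\to W(\cG)$. We use the following properties.

\begin{enumerate}
\item[(W1)] There are natural products
$W(\cG)\otimes W(\cG')\to W(\cG\otimes\cG')$ and pullbacks
$f^{-1}W(\cG)\to W(f^{-1}\cG)$ under analytic maps.
\item[(W2)] Let $Y$ be closed and subanalytic. Call a smooth function on its
complement {\em moderate} if each derivative is locally bounded by a negative
power of the distance to $Y$. If $\cG|_Y=0$, moderate functions act on $W(\cG)$.
\item[(W3)] Let $p:N'\times N\to N$ be a projection. A continuous
${\cal C}^\infty(N)$-linear map
${\cal C}_c^\infty(N'\times N)\to{\cal C}_c^\infty(N)$ induces a map from
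compactly supported sections of $W(p^{-1}\cG)$ to those of $W(\cG)$.
\item[(W4)] The de Rham complex of $W(\cG)$ is a soft resolution of $\cG$.
\end{enumerate}

For (W4) see \cite{KS2}, and also \cite{BP}. The operations in (W1)--(W3) are
the usual ones for the sheaves $\C_U$, since they preserve flatness. They extend
by exactness, because a constructible sheaf is the cokernel of a map between
locally finite sums of sheaves $\C_U$. For the same reason they are natural in
$\cG$ and obey the usual identities of calculus. By \L ojasiewicz's inequality,
analytic pullbacks of moderate functions are moderate.

Now let $\cG$ be a bounded complex of constructible sheaves on a complex
manifold and let $E$ be a holomorphic vector bundle. We denote by
$\A(\cG,E)$ the total complex of compactly supported $E$-valued
$(0,\ast)$-forms with coefficients in $W(\cG)$. We write $D$ for its
differential and $H^q_\infty(\cG,E)$ for its cohomology. By exactness,
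$H^q_\infty(\,\cdot\,,E)$ is a functor on the derived category. For example, if
$\cG$ is the constant sheaf on the closure of a bounded domain with analytic
boundary, we get the Dolbeault cohomology of forms smooth up to the boundary.

\separate

Next we recall the definition of the characteristic cycle (\cite{KS1},
Sections 3.7, 4.4 and 9.4). For a constructible complex $\F$ on $M$ put
$$
\F^\vee=\RHom(\F,\C_M),\qquad \K=\F\boxtimes\F^\vee .
$$
Let $\Delta\subset M\times M$ be the diagonal. Evaluation gives a morphism
$\tr:\K\to\C_\Delta$, and $H^{2n}_\Delta(M\times M,\K)=\Hom(\F,\F)$.
Let $\nu\K$ be the specialization of $\K$ along $\Delta$. It lives on $TM$,
where the normal vector attached to $(z,w)$ is $z-w$.

Let $q$ and $r$ be the projections of $TM\times_MT^*M$ to its two factors.
The functor
$$
\Phi({\cal L})=Rq_!\bigl(r^{-1}{\cal L}\otimes
\C_{\{\re\langle\zeta,v\rangle\ge0\}}\bigr)
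$$
is a shift of the inverse Fourier-Sato transform. It is an equivalence between
conic complexes on $T^*M$ and on $TM$, and
\begin{equation}\label{fourier}
H^{2n}_M(TM,\Phi({\cal L}))=H^0(T^*M,{\cal L}),\qquad
\Phi(\C_{T^*M}[2n])=\C_M .
\end{equation}
We have $\nu\K=\Phi(\mu hom(\F,\F))$, and the support of $\mu hom(\F,\F)$ is the
microsupport $\Lambda=SS(\F)$. So the identity of $\F$ and the trace give
morphisms
\begin{equation}\label{CC}
\C_\Lambda\longrightarrow\mu hom(\F,\F)\longrightarrow\C_{T^*M}[2n].
\end{equation}
The composition is a class in $H^{2n}_\Lambda(T^*M)$. Its Poincar\'e dual is the
conic subanalytic cycle $Ch(\F)$, with signs normalized by $Ch(\C_M)=[M]$.

In the same way, let $g$ be an automorphism of $M$ which lifts to $\F$. The lift
is a class in $H^{2n}(M\times M,\K)$ with support on the graph $w=g^{-1}z$.
Applying $\tr$ gives a class in $H^{2n}(M)$ with support on the fixed point set.
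Its component at an isolated fixed point $x$ is the {\em local Lefschetz number}
$m_x(g,\F)$; compare \cite{Ka,GM} and \cite{KS1}, Section 9.6. It equals $1$
for the constant sheaf at a nondegenerate fixed point.

\section{Statement of the Main Result}

\begin{conditions}\label{conditions}{\em
Let $\F$ be a bounded complex of $\G$-equivariant constructible sheaves on $M$.
We assume:
\begin{enumerate}
\item the sheaves in the complex have compact support;
\item $\mu$ is proper on $\Lambda=SS(\F)$. Equivalently, $\mu(\zeta)\ne0$ for
every nonzero $\zeta\in\Lambda$.
\end{enumerate}}
\end{conditions}

Equivariance, compactness and homogeneity then give, for some $c>0$,
\begin{equation}\label{proper}
\mu(\Lambda)\subset i\gr^*,\qquad
|\mu(\zeta)|\ge c|\zeta|\quad\text{for }\zeta\in\Lambda .
\end{equation}

\begin{ex}{\em
The second condition holds for every $\F$ if the vector fields $X_M$,
$X\in\gc$, span $TM$. This covers flag varieties. It also covers a cocompact
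lattice $\Gamma_0$ in a real form $\G\subset G_\C$, with $\F$ the constant sheaf
on $\G/\Gamma_0\subset G_\C/\Gamma_0$; the representation is then
${\cal C}^\infty(\G/\Gamma_0)$.
The conditions hold for $\F=\C_M$ and any group if $M$ is compact.
They hold for the constant sheaf on a relatively compact invariant domain with
analytic boundary, or on its closure, if no orbit in the boundary is tangent to
the complex tangent hyperplanes. Nothing is required of the Levi form.
\qed}
\end{ex}

The complex $\A(\F,E)$ consists of Fr\'echet representations $\pi$ of $\G$.
A test density $\phi$ on $\G$ therefore acts on $H^q_\infty(\F,E)$ by
$\pi(\phi)=\int\pi(g)\phi(g)$. We do not know that the differentials have closed
range, so we use a notion of trace which does not involve topology.

\begin{df}{\em
An endomorphism $T$ of a vector space $H$ is {\em summable} if the following
holds. For each $\lambda\ne0$ there is a $T$-stable decomposition
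$H=H_\lambda\oplus H'_\lambda$ such that $H_\lambda$ is finite-dimensional and
$T-\lambda$ is nilpotent on $H_\lambda$ and bijective on $H'_\lambda$.
Moreover, $\sum|\lambda|\dim H_\lambda<\infty$. We then put
$\tr T=\sum\lambda\dim H_\lambda$.}
\end{df}

By Lidskii's theorem, a trace class operator on a Hilbert space is summable and
has its usual trace. Between a $\C[T]$-module killed by a power of $T-\lambda$
and one on which $T-\lambda$ is bijective there are no nonzero homomorphisms or
extensions. Hence summability is preserved by kernels, cokernels and extensions,
and the trace is additive in exact sequences.

\begin{thm}\label{main}
Let $\G$ be any Lie group acting on a complex manifold $M$ and on a holomorphic
vector bundle $E$ as above, and let $\F$ satisfy Conditions \ref{conditions}.
\begin{enumerate}
\item For every test density $\phi$ on $\G$, the operator $\pi(\phi)$ is
summable on each $H^q_\infty(\F,E)$, and
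$$
\Theta(\phi)=\sum_q(-1)^q\tr\bigl(\pi(\phi)\,|\,H^q_\infty(\F,E)\bigr)
$$
is a conjugation invariant distribution on $\G$.
\item There is a neighborhood of $0$ in $\gr$, independent of $E$, such that
for every test density $\phi$ supported in it
\begin{equation}\label{mainequation}
\Theta(\exp_*\phi)=\frac1{(-2\pi i)^n}\int_{Ch(\F)}\Bigl(\int_{\gr}
e^{\mu(X)+\sigma}\wedge\Td(M,X)\wedge\ch(E,X)\,\phi(X)\Bigr).
\end{equation}
\item Suppose that the fixed points of $g\in\G$ in $\supp\F$ are nondegenerate.
Then $\Theta$ is an analytic function near $g$, and
$$
\Theta(g)=\sum_{x\in\supp\F,\ gx=x} m_x(g,\F)\,
\frac{\tr(g\,|\,E_x)}{\det(1-g^{-1}\,|\,T_xM)} .
$$
\end{enumerate}
\end{thm}

By (\ref{proper}), the inner integral in (\ref{mainequation}) decays rapidly
along $Ch(\F)$, so the outer one converges. Parts 2 and 3 both come from one
formula, valid on all of $\G$ (Proposition \ref{trace}).

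The next statement compares $\Theta$ with characters in the sense of
Harish-Chandra.

\begin{prop}\label{HC}
Suppose that Conditions \ref{conditions} hold already for a compact subgroup
$K_\R\subset\G$. Then the $K_\R$-isotypic components of $H^q_\infty(\F,E)$ are
finite-dimensional and coincide with those of the ordinary sheaf cohomology
$H^q(M,\F\otimes{\cal O}(E))$. If $\phi$ is left and right $K_\R$-finite, then
$\Theta(\phi)$ is the alternating sum of the traces of the finite rank operators
$\pi(\phi)$ on the latter spaces.
\end{prop}

This applies to a maximal compact subgroup of a reductive group acting on its
flag variety. Indeed, $\mu(\Lambda)$ then consists of nilpotent elements of
$i\gr^*$, while the elements of $i\gr^*$ vanishing on the Lie algebra of $K_\R$
are semisimple. Since $K_\R$-finite test densities are dense, $\Theta$ is in
this case the Harish-Chandra character of the virtual representation of
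\cite{KaSchm}. Parts 2 and 3 of Theorem \ref{main} are thus the analogues, for
all Lie groups, of the two formulas of \cite{SchV}.

\begin{ex}\label{disc}{\em
Let $U(1)=\{e^{ix}\}$ rotate $\C P^1$, let $E$ be trivial, and let $\F$ be the
constant sheaf on the closed unit disc. Use the flat metric near the disc, so
that $\Td=ix/(1-e^{-ix})$. Only the conormal part $\xi=-t\bar z$, $|z|=1$,
$t\ge0$, of $Ch(\F)$ contributes. Near $x=0$, formula (\ref{mainequation}) reads
$$
\sum_{k\ge0}e^{-ikx}=\frac{ix}{1-e^{-ix}}\int_0^\infty e^{-ixt}\,dt .
$$
For the constant sheaf on the unit circle, both sides equal $2\pi\delta(x)$,
while the fixed point sum is zero. So the regular elements determine neither the
character nor the integral. In particular, local integrability of the fixed
point sum does not suffice to extend the localization formula to all of $\gr$,
contrary to the last assertion of the main theorem of \cite{L1} (in its arXiv
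version).
\qed}
\end{ex}

\section{Existence of the Character} \label{existence}

Fix $g_0\in\G$ and a relatively compact open neighborhood $M'$ of $\supp\F$.
Let $B_\R$ be a small open cube around $0$ in $\gr$, with a fixed orientation.
Put
$$
B=B_\R+iB_\R,\qquad N=B\times M',\qquad S=B_\R\times\supp\F ,
$$
and let $p:N\to M$ be the projection. Integrating the operators $L_X$ for
$X\in B$, we obtain a holomorphic map and a holomorphic isomorphism
$$
a:N\to M,\quad a(X,z)=\exp(-X)g_0^{-1}z,\qquad a^*E\simeq p^*E .
$$
Let $Z=\{a=p\}\subset N$ be the fixed point set. It may be singular and of any
dimension.

Let $\phi$ be a test density supported in $g_0\exp(B_\R)$. We view it as an
$m$-form on $B_\R$ and extend it to a compactly supported $(m,0)$-form
$\tilde\phi$ on $B$ such that $\db\tilde\phi$ is flat on $B_\R$. Let $\Omega$ be
the line bundle spanned by $dX_1\wedge\dots\wedge dX_m$. Then $\tilde\phi$
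defines a class $\phi\in H^0_\infty(\C_Y,\Omega)$ for every closed subanalytic
$Y\subset S$, independent of the extension.

\subsection*{The topological class}

Let $\tau:\C_{B_\R}\to\C_B[m]$ be the Thom class. Equivariance gives an
isomorphism $\epsilon:a^{-1}\F\to p^{-1}\F$ over $B_\R\times M'$. Together they
give a morphism
\begin{equation}\label{taueps}
\tau\otimes\epsilon:\ \C_{B_\R\times M'}\otimes a^{-1}\F
\longrightarrow p^{-1}\F[m].
\end{equation}
A covector in $SS(a^{-1}\F)$ is the pullback of some $\zeta\in\Lambda$. Its
component along $B$ is $\mu(\zeta)$ composed with an invertible linear map.
Covectors in $SS(p^{-1}\F)$ have no component along $B$. By Conditions
\ref{conditions}, the two microsupports meet only in the zero section. Hence, by
Proposition 5.4.14 of \cite{KS1}, the canonical morphism
\begin{equation}\label{nonchar}
p^{-1}\F\otimes a^{-1}\F^\vee\longrightarrow\RHom(a^{-1}\F,p^{-1}\F)
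\end{equation}
is an isomorphism. Its source is supported over $\supp\F$. So (\ref{taueps})
corresponds to a morphism
$$
u:\ \C_S\longrightarrow p^{-1}\F\otimes a^{-1}\F^\vee[m].
$$
On $Z$ we can apply the trace, and we obtain
$$
c(\F):\ \C_{S\cap Z}\longrightarrow\C_Z[m],\qquad
c(\F)\phi\in H^m_\infty(\C_Z,\Omega).
$$

\subsection*{The holomorphic class}

A {\em residual pair} $(\rho,\beta)$ consists of a smooth $\db$-closed relative
$(n,n)$-form $\rho$ on $N$ and a moderate relative $(n,n-1)$-form $\beta$ on
$N\setminus Z$ such that $\db\beta=-\rho$ there. A class in
$H^m_\infty(\C_Z,\Omega)$ is represented by a smooth compactly supported form
$\psi$ with $\db\psi$ flat on $Z$. We set
$$
\Res_{(\rho,\beta)}\psi=\int_N(\rho\wedge\psi+\beta\wedge\db\psi).
$$
By Stokes' formula this depends only on the class of $\psi$. Call two pairs
{\em equivalent} if their difference is
\begin{equation}\label{trivial}
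(-\db\eta,\ \eta+\db\gamma),
\end{equation}
where $\eta$ is of class ${\cal C}^1$ on $N$ and $\gamma$ is moderate on
$N\setminus Z$. Again by Stokes' formula, equivalent pairs have the same $\Res$.

Let $\delta(z,w)$ be the kernel of the identity operator on $E$-valued
$(0,\ast)$-forms. It is a $\db$-closed $(0,n)$-current on $M\times M$ with
values in $E\boxtimes(E^*\otimes\bigwedge^nT^*M)$. Apply to it a properly
supported pseudodifferential parametrix for the Dolbeault complex of
$M\times M$. We get
\begin{equation}\label{parametrix}
\delta=\rho_0+\db\beta_0
\end{equation}
with $\rho_0$ smooth and $\beta_0$ locally integrable and conormal to $\Delta$.
The derivatives of $\beta_0$ of order $j$ are
$O(\operatorname{dist}(z,w)^{1-2n-j})$. Pull $\rho_0$ and $\beta_0$ back by
$(a,p):N\to M\times M$ and take the trace on $E$. The result is a residual pair
$(\rho_E,\beta_E)$, which we call the {\em Lefschetz pair}. This use of a
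parametrix follows D.~Toledo and Y.~L.~Tong \cite{TT}.

\begin{prop}\label{trace}
Part 1 of Theorem \ref{main} holds. For $\phi$ supported in $g_0\exp(B_\R)$,
$$
\Theta(\phi)=\pm\Res_{(\rho_E,\beta_E)}\bigl(c(\F)\phi\bigr).
$$
\end{prop}

\pf
{\em Step 1: smooth kernels.}
On cohomology, $\pi(\phi)$ is pullback to $B_\R\times M'$ by $a$, followed by
$\epsilon$ and by integration against $\phi$. This description uses $\F$ and
$\epsilon$ only in the derived category. So we may replace $\F$ by an isomorphic
complex which is not equivariant term by term.

Choose a fine triangulation adapted to $\F$. Represent $\F^\vee$ by a bounded
complex of finite sums of sheaves $\C_U$, where the $U$ are open stars with
closure in $M'$. Nonempty intersections of open stars are open stars, so
$\RHom(\C_U,\C_M)=\C_{\overline U}$. We may therefore take for $\F$ the dual
complex of sheaves $\C_{\overline U}$. The pairing $\F^\vee\otimes\F\to\C_M$ is
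then a map of complexes; we denote it by $\langle\ ,\ \rangle$. Put
$V=\A(\F,E)$.

Let $k$ be a cocycle of degree $n$ in
$\A(\K,E\boxtimes(E^*\otimes\bigwedge^nT^*M))$. It defines a chain map of $V$,
$$
T_kv=\int_{w\in M}\langle k(z,w),v(w)\rangle .
$$
Its matrix entries integrate a smooth kernel over one star and restrict the
result to the closure of another. Hence $T_k$ factors as $V\to{\cal H}\to V$,
where ${\cal H}$ is the sum of the spaces of $L^2$ forms on the stars. The
opposite composition ${\cal H}\to V\to{\cal H}$ is of trace class, and its trace
is the integral of its kernel over the diagonal. The kernel and cokernel of
$V\to{\cal H}$ are killed by the respective operators. So $T_k$ is summable on
each term of $V$, with the same trace. It is therefore summable on cohomology,
and
\begin{equation}\label{str}
\sum_q(-1)^q\tr\bigl(T_k\,|\,H^q(V)\bigr)=\pm\int_M\tr(k|_\Delta).
\end{equation}
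On the right, the trace is taken on $E$ and, with the usual sign rule, on $\F$.
(For this way of passing to cohomology compare \cite{Gu1}.)

\separate

{\em Step 2: a smooth kernel for $\pi(\phi)$.}
Work on $N\times M$, with coordinates $(X,z,w)$, and write $\K$ also for the
pullback of $\K$. Let $\Delta_a\simeq N$ be the graph $w=a(X,z)$. The restriction
of $\K$ to it is the source of (\ref{nonchar}). Regard $u$ as a morphism of
sheaves on $N\times M$ supported on $\Delta_a$, and apply it to $\tilde\phi$.
We get a class in $H^m_\infty(\K\otimes\C_{\Delta_a},\Omega)$. By exactness of
$W$, it is represented by a cochain $\omega\in\A(\K,\Omega)$ such that $D\omega$
has coefficients in $\K\otimes\C_{(N\times M)\setminus\Delta_a}$.

Pull (\ref{parametrix}) back by the submersion $(X,z,w)\mapsto(a(X,z),w)$, keeping
the notation. By (W2) the product $\beta_0\wedge D\omega$ has coefficients in
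$W(\K)$. So
$$
k=\int_B(\rho_0\wedge\omega+\beta_0\wedge D\omega)
$$
is a smooth kernel as in Step 1. It is a cocycle because $\db\beta_0=-\rho_0$
off $\Delta_a$.

Let $v\in V$ be a cocycle and put $f=\langle\omega,v(w)\rangle$. Since $\beta_0$
is conormal to a graph over $N$, integration against it over $B\times M$ is an
operation of the kind (W3). By (\ref{parametrix}),
$$
\delta\wedge f=\rho_0\wedge f+\beta_0\wedge Df+D(\beta_0\wedge f).
$$
Integrating, we see that $T_kv$ is cohomologous to
$\pm\int_B\langle\omega|_{\Delta_a},a^*v\rangle$. By the definition of $u$, the
class of the last integrand is the image of $\tilde\phi\wedge a^*v$ under
(\ref{taueps}).

Now $\tau$ followed by integration over $B$ is, up to sign, integration over
$B_\R$. In one variable, $\tau$ is the connecting morphism of
$$
0\to\C_{\{\im X>0\}}\to\C_{\{\im X\ge0\}}\to\C_\R\to0
$$
followed by the inclusion into the constant sheaf, and the assertion is Stokes'
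formula on the half-plane. The general case follows one variable at a time.
Thus $\pm T_k$ induces $\pi(\phi)$ on cohomology.

\separate

{\em Step 3: the trace.}
The form $\psi=\tr(\omega|_{z=w})$ on $N$ represents $c(\F)\phi$. So (\ref{str})
gives the stated formula.

By a partition of unity, every $\pi(\phi)$ is induced by a smooth kernel on the
same complex $V$. Hence it is summable, and $\Theta$ is linear by (\ref{str}).
Conjugate densities give conjugate operators, so $\Theta$ is invariant.

It remains to prove continuity. Let $\phi$ be supported in a smaller open cube
$B'_\R$, so that it is a cocycle for the sheaf
$\cG=\C_{B'_\R\times\supp\F}$. Represent the morphism $\cG\to\C_Z[m]$ by a
surjective quasi-isomorphism $\cG'\to\cG$ and a chain map $\cG'\to\C_Z[m]$, where
$\cG'$ has compact support. The cocycles of $\A(\cG',\Omega)$ map onto those of
$\A(\cG,\Omega)$. Both are Fr\'echet spaces, and $\Res$ is continuous on the
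former. The open mapping theorem finishes the proof.
\qed

\noindent{\it Proof of Proposition \ref{HC}.}
Let $e$ be the density on $K_\R$ which projects onto a finite set of
$K_\R$-types. The projection $\pi(e)$ is summable on $H^q_\infty(\F,E)$, so it has
finite rank there. The density $e$ extends holomorphically to a complex
neighborhood of $K_\R$. Construct $u$ for the group $K_\R$, with this
neighborhood in place of $B$. As $e$ is holomorphic, $u(e)$ has a representative
$\omega$ with coefficients in the ordinary tensor product
$p^{-1}\F\otimes a^{-1}\F^\vee\otimes{\cal C}^\infty$. Then
$v\mapsto\pm\int\langle\omega,a^*v\rangle$ maps $V$ to the Dolbeault complex of
$\F\otimes{\cal O}(E)$. By the computation which ends Step 2, both compositions
with the natural map in the other direction induce $\pi(e)$. So the two images
of $\pi(e)$ are isomorphic. Finally, a $K_\R$-finite $\phi$ satisfies
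$\phi=e*\phi*e$ for some $e$.
\qed

\section{The Class $c(\F)$ and the Cycle $Ch(\F)$}

In this section and the next, $g_0=1$. Then $a(X,\cdot)$ is the time one flow of
$X_M$. If $B$ is small, the distance from $z$ to $a(tX,z)$ is comparable to
$|t|\,|X_M(z)|$ for $|t|<2$. In particular $Z=\{(X,z):X_M(z)=0\}$.

Fix an inner product on $\gr$, and let $Y(\zeta)\in\gr$ be the vector dual to
$\im\mu(\zeta)|_{\gr}$. By (\ref{proper}), for $\zeta\in\Lambda$ and
$X,Y\in\gr$,
\begin{equation}\label{realpart}
\re\langle\mu(\zeta),X+iY\rangle=-(Y(\zeta),Y),\qquad |Y(\zeta)|\ge c|\zeta| .
\end{equation}
For $0\le s\le1$ define
$$
h_s:\gr\times\Lambda\to\gc\times T^*M,\qquad
h_s(X,\zeta)=\bigl(X+isY(\zeta),\,(1-s)\zeta\bigr).
$$
The map $h_1$ is proper and takes values in $\gc\times M$. Let $Q$ be its image
and let
$$
\Gamma=(h_1)_*\bigl(\gr\times Ch(\F)\bigr),
$$
both restricted to $N$. By (\ref{realpart}), $Q\cap Z=S\cap Z$. The cycle
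$\Gamma$ has codimension $m$, so its Poincar\'e dual is a morphism
$[\Gamma]:\C_Q\to\C_N[m]$.

\begin{prop}\label{cycle}
The morphism $c(\F)$ is the restriction of $\pm[\Gamma]$ to $Z$.
\end{prop}

\pf
{\em Step 1: a description of $u$.}
The morphism (\ref{nonchar}) is the cup product with the Thom class of the graph,
$$
\K|_{\Delta_a}\longrightarrow R\Gamma_{\Delta_a}\K[2n]
\simeq\RHom(a^{-1}\F,p^{-1}\F)
$$
(\cite{KS1}, Propositions 3.1.13 and 3.4.4). Let $\lambda$ denote this cup product
followed by integration over $\im X$. The integration cancels $\tau$, so
\begin{equation}\label{lambda}
\lambda(u)=\pm\epsilon .
\end{equation}
Write $\lambda_0$ for the same operation on the slice $\re X=0$. Then
$\lambda_0(u)=\pm\mathrm{id}_\F$ in $H^{2n}_\Delta(M\times M,\K)$.

\separate

{\em Step 2: linearization.}
Consider the deformation of $M\times M$ to the normal bundle of $\Delta$. It has
local coordinates $(t,z,v)$ with $w=z-tv$. Let $j$ be the inclusion of
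$\{t>0\}$ and put $\tilde\K=Rj_*\K$, so that $\tilde\K|_{t=0}=\nu\K$. The map
$(t,X,z)\mapsto(t,z,a(tX,z))$ extends to an analytic map $b$ from
$(-2,2)\times N$ to the deformation space. At $t=0$ it is the linear map
$$
b_0(X,z)=-X_M(z)\in TM .
$$

We claim that $b$ is non-characteristic for $\tilde\K$. Over $t>0$, the
$dv$-component of a covector in $SS(\tilde\K)$ lies in $\Lambda$. By Theorem
6.3.1 of \cite{KS1}, the same holds at $t=0$. If the pullback of the covector
vanishes along $B$, this component lies in $\mu^{-1}(0)$ and hence is zero. Since
$b$ preserves $t$ and $z$, a covector without $dv$-component has zero pullback
only if it is zero. This proves the claim.

By Proposition 5.4.13 of \cite{KS1}, $b^{-1}\tilde\K$ is a shift of
$b^!\tilde\K$. As $b^!$ commutes with $Rj_*$, it is the direct image of its
restriction to $t>0$. The pullback of $u$ under $(t,X,z)\mapsto(tX,z)$, defined for
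$t>0$, therefore extends to $t=0$. There it gives a class
$$
u_0\in H^m_S(N,b_0^{-1}\nu\K).
$$
The trace maps $b^{-1}\tilde\K$ to the constant sheaf on $[0,2)\times Z$. By
homotopy invariance, $c(\F)=\tr u_0$. The operation $\lambda_0$ makes sense for
the graph of $b$, and it commutes with restriction to a value of $t$. Hence
\begin{equation}\label{u0}
\lambda_0(u_0)=\pm\mathrm{id}_\F\quad\text{in }H^{2n}_M(TM,\nu\K).
\end{equation}

\separate

{\em Step 3: the Fourier transform.}
Let $q:\gc\times T^*M\to\gc\times M$ be the projection, and let
$P=\{(X,\zeta):\re\langle\mu(\zeta),X\rangle\ge0\}$. By base change,
$$
J({\cal L}):=b_0^{-1}\Phi({\cal L})=Rq_!({\cal L}\otimes\C_P).
$$
Suppose that ${\cal L}$ is supported in $\Lambda$. By (\ref{realpart}),
$J({\cal L})$ is constant in the direction of $\re X$. So its cohomology with
support in $S$ is unchanged by restriction to $\re X=0$. The $dv$-components of
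$SS(\Phi({\cal L}))$ lie in $\Lambda$ (\cite{KS1}, Theorem 5.5.5). By
(\ref{realpart}), the restriction of $b_0$ to $\re X=0$ is therefore
non-characteristic, and the cup product with the Thom class of its graph is an
isomorphism. With (\ref{fourier}) we obtain an isomorphism, natural in
${\cal L}$,
\begin{equation}\label{iso}
\lambda_0:\ H^m_S(N,J({\cal L}))\ \simeq\ H^0(T^*M,{\cal L}).
\end{equation}

Take ${\cal L}=\C_\Lambda$. The graph
$\Sigma=\{(X+iY(\zeta),\zeta):X\in\gr,\ \zeta\in\Lambda\}$ has a Thom class
$$
\tau_\Sigma:\C_\Sigma\to\C_{\gc\times\Lambda}[m].
$$
By (\ref{realpart}), $\Sigma$ meets $P$ only where $\zeta=0$, and over $N$ this
intersection is $S$. Restrict $\tau_\Sigma$ to $P$ and apply $Rq_!$. We get a
class $u_\Lambda\in H^m_S(N,J(\C_\Lambda))$.

Its image under (\ref{iso}) is a locally constant function on $\Lambda$. Since
$\Lambda$ is closed and conic, it suffices to evaluate this function at a zero
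covector. By naturality we may then replace $\Lambda$ with that single point.
In this case $u_\Lambda$ is the Thom class of $\gr$ in $\gc$, and the value is
$\pm1$. Comparing with (\ref{u0}), we conclude that $u_0$ is the image of
$\pm u_\Lambda$ under the first arrow of (\ref{CC}).

Consequently $c(\F)$ is the image of $\pm u_\Lambda$ under the composition
(\ref{CC}). Now $\tau_\Sigma$ followed by (\ref{CC}) is the Poincar\'e dual of
the cycle $\gr\times Ch(\F)$ placed on $\Sigma$. Its direct image under $q$ is
$[\Gamma]$. Finally, restriction to $P$ induces the restriction
$$
\C_{\gc\times M}=Rq_!\C_{\gc\times T^*M}[2n]\longrightarrow Rq_!\C_P[2n]=\C_Z ,
$$
because a closed half-space has no cohomology with compact support.
\qed

\section{The Todd Form}

Fix a Hermitian metric on $M$. Off $Z$ let
$\theta=\langle\,\cdot\,,X_M\rangle/|X_M|^2$. This is a relative $(1,0)$-form
with $\iota\theta=1$. As in \cite{B}, the form
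\begin{equation}\label{bott}
\vartheta=\sum_{j\ge0}\theta\wedge(\db\theta)^j\wedge\alpha
\qquad\text{satisfies}\qquad(\db-\iota)\vartheta=-\alpha .
\end{equation}
Let $\rho_\alpha$ and $\beta_\alpha$ be the components of $\alpha$ and
$\vartheta$ of holomorphic degree $n$. They form a residual pair.

\begin{prop}\label{todd}
If $B$ is small enough, independently of $E$, the Lefschetz pair is equivalent to
$\pm(2\pi i)^{-n}(\rho_\alpha,\beta_\alpha)$.
\end{prop}

\pf
We pull both pairs back from a space in which the fixed point set is smooth.

\separate

{\em Step 1: the space of jets.}
Holomorphic vector fields together with a linear lift to $E$ are the sections of a
holomorphic vector bundle on $M$, the Atiyah algebroid of $E$. Let $k=2n+4$.
Let ${\cal U}$ be the complex manifold of $k$-jets of such sections at points
$z\in M'$, subject to the condition that the jet of the vector field is small.
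Let $x\in T_zM$ be the value of the vector field. Then
${\cal Z}=\{x=0\}$ is a submanifold of codimension $n$. For small $B$, taking the
jet of $L_X$ at $z$ defines a holomorphic map
$$
\kappa:N\to{\cal U},\qquad \kappa^{-1}({\cal Z})=Z .
$$
Let $\delta_0$ be the $(0,n)$-current on $\C^n$ given by the Dirac mass at the
origin. It satisfies $\delta_0(Cx)=(\det C)^{-1}\delta_0(x)$ for an invertible
holomorphic matrix $C$. Hence
$\delta_{\cal Z}=\delta_0(x)\,dz_1\wedge\dots\wedge dz_n$ is a well-defined
relative current on ${\cal U}$.

\separate

{\em Step 2: the pair $(\rho_\alpha,\beta_\alpha)$.}
For both $E$ and $TM$, the matrix $l$ in (\ref{frame}) is a holomorphic function
of the $1$-jet of $L_X$. So $\alpha$, $\theta$ and $\vartheta$ are pullbacks of
relative forms on ${\cal U}$. These satisfy (\ref{bott}), with $\iota$ the
contraction by $x$. The leading singular term of $\beta_\alpha$ is the degree zero
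component $\alpha_{[0]}$ times the Bochner-Martinelli kernel in $x$. All other
terms are $O(|x|^{2-2n})$ and have no residue. Thus, as currents on ${\cal U}$,
\begin{equation}\label{res1}
\rho_\alpha+\db\beta_\alpha=\pm(2\pi i)^n\,\alpha_{[0]}\,\delta_{\cal Z}.
\end{equation}

\separate

{\em Step 3: the Lefschetz pair.}
Cover $\overline{M'}$ by finitely many coordinate balls, trivialize $E$ on them,
and choose a partition of unity $\chi_i$. In the $i$-th chart, represent a jet by
its Taylor polynomial and follow the flow from $z$ for time one. Over a
neighborhood of $\supp\chi_i$ this gives a holomorphic map $e_i$ from ${\cal U}$
to $M$, with an identification $E_{e_i}\simeq E_z$. The map $(e_i,z)$ is a
submersion, and $|e_i-z|$ is comparable to $|x|$. Pull (\ref{parametrix}) back by
this map and take the trace. We get $\delta_i=\rho_i+\db\beta_i$.

At a point of ${\cal Z}$, let $l_E$ and $l_T$ be the endomorphisms by which the jet
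acts on $E_z$ and $T_zM$. The Jacobian matrix of the vector field is $-l_T$.
Solving the linearized equation of the flow gives
$$
e_i-z=\frac{1-e^{-l_T}}{l_T}\,x+O(|x|^2).
$$
The identification of the fibers of $E$ is $e^{l_E}$ there. Therefore
\begin{equation}\label{res2}
\delta_i=\pm\det\Bigl(\frac{l_T}{1-e^{-l_T}}\Bigr)\tr(e^{l_E})\,\delta_{\cal Z}
=\pm\alpha_{[0]}\,\delta_{\cal Z}.
\end{equation}

The trajectories stay within $O(|x|)$ of $z$. So two lifted vector fields with the
same $k$-jet at $z$ have flows from $z$ which differ by $O(|x|^{k+1})$. The
difference is holomorphic in the parameters. By Cauchy's estimates, its
derivatives of order $j\le3$ are $O(|x|^{k+1-j})$. With the bounds on $\beta_0$,
this shows that $\beta_i-\beta_{i'}$ and its derivatives of order at most $2$ are
$O(|x|^2)$. Thus $\beta_i-\beta_{i'}$ is of class ${\cal C}^2$. Put
$$
\beta_{\cal U}=\sum\chi_i\beta_i,\qquad
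\rho_{\cal U}=\sum\chi_i\rho_i-\sum\db\chi_i\wedge\beta_i .
$$
Since $\sum\db\chi_i=0$, the form $\rho_{\cal U}$ is of class ${\cal C}^1$. By
(\ref{res2}),
$\rho_{\cal U}+\db\beta_{\cal U}=\pm\alpha_{[0]}\delta_{\cal Z}$.

The same estimates compare $e_i\circ\kappa$ with $a$ on $N$. They show that
$\eta=\kappa^*\beta_{\cal U}-\beta_E$, extended by zero on $Z$, is of class
${\cal C}^1$. We have $\kappa^*\rho_{\cal U}-\rho_E=-\db\eta$ off $Z$, and both
sides vanish at the points of $Z$. So the Lefschetz pair differs from
$\kappa^*(\rho_{\cal U},\beta_{\cal U})$ by a pair of the form (\ref{trivial}).

\separate

{\em Step 4: comparison.}
On ${\cal U}$, let $(\rho',\beta')$ be the difference of
$(\rho_{\cal U},\beta_{\cal U})$ and
$\pm(2\pi i)^{-n}(\rho_\alpha,\beta_\alpha)$. By (\ref{res1}) we can choose the
sign so that $\db\beta'=-\rho'$ as currents. Let $T$ be a properly supported
parametrix for the Dolbeault complex of ${\cal U}$ with values in
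$\bigwedge^nT^*M$. Then
$$
\beta'=\db\gamma+\eta',\qquad \gamma=T\beta',\qquad
\eta'=-T\rho'+(\text{smooth}),
$$
and $\rho'=-\db\eta'$. Since $T$ has order $-1$, the form $\eta'$ is of class
${\cal C}^1$.

The form $\gamma$ is smooth and moderate off ${\cal Z}$. To estimate it at a point
at distance $d$ from ${\cal Z}$, split $\beta'$ by a cutoff supported in the ball
of radius $d/2$ about that point. The near part has ${\cal C}^j$ norms polynomial in
$1/d$. The far part is integrable, and on its support the derivatives of the kernel
of $T$ are polynomial in $1/d$.

So $(\rho',\beta')$ has the form (\ref{trivial}), and its pullback by $\kappa$ has
this form too.
\qed

\section{Proof of Theorem \ref{main}}

Part 1 was proved in Proposition \ref{trace}. For part 2, Propositions
\ref{trace} and \ref{todd} give
\begin{equation}\label{step}
\Theta(\exp_*\phi)=\pm(2\pi i)^{-n}
\Res_{(\rho_\alpha,\beta_\alpha)}\bigl(c(\F)\phi\bigr).
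\end{equation}

We first write the right side as an integral over $\Gamma$. Let $\cG$ be a
constructible complex on $N$. Lift a cocycle of $\A(\cG\otimes\C_Z,\Omega)$ to a
cochain $\psi$ of $\A(\cG,\Omega)$. By (W2), the form
$\rho_\alpha\wedge\psi+\beta_\alpha\wedge D\psi$ has coefficients in $W(\cG)$. It
is $D$-closed and of top holomorphic degree, so it is a de Rham cocycle. By (W4) we
obtain a map
$$
H^q_\infty(\cG\otimes\C_Z,\Omega)\longrightarrow H_c^{q+m+2n}(N,\cG),
$$
natural in $\cG$. Apply naturality to $[\Gamma]:\C_Q\to\C_N[m]$ and use
Proposition \ref{cycle}. We get
\begin{equation}\label{overGamma}
\Res_{(\rho_\alpha,\beta_\alpha)}\bigl(c(\F)\phi\bigr)
=\pm\int_\Gamma(\rho_\alpha\wedge\tilde\phi+\beta_\alpha\wedge\db\tilde\phi).
\end{equation}

Next we deform $\Gamma$ to $\gr\times Ch(\F)$. On $B\times T^*M'$ consider the form
$$
\Xi=I(\alpha)\wedge\tilde\phi+I(\vartheta)\wedge\db\tilde\phi .
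$$
By Lemma \ref{closed} and (\ref{bott}), it is closed off the preimage of $Z$. On
the zero section it is the integrand of (\ref{overGamma}). For $\zeta\in\Lambda$,
(\ref{realpart}) gives
$$
|\zeta|\cdot|(X+isY(\zeta))_M|\ \ge\ s|Y(\zeta)|^2\ \ge\ c\,|\zeta|\cdot|sY(\zeta)| .
$$
So all the maps $h_s$ take values in the closed set where $|X_M|\ge c|\im X|$. On
this set the flatness of $\db\tilde\phi$ absorbs the singularities of $\vartheta$
and of all its derivatives. Hence $\Xi$ is a closed Whitney form there, and its
second term vanishes when $\im X=0$.

Apply Stokes' formula to $h^*\Xi$ on the chain
$[0,1]\times\gr\times(Ch(\F)\cap\{|\zeta|\le R\})$. On the face $|\zeta|=R$ the
integrand vanishes unless $s=O(1/R)$, because $\tilde\phi$ has compact support.
There it has the form
$$
e^{i(1-s)(Y(\zeta),X)}\ e^{-s(1-s)|Y(\zeta)|^2}\ f(s,X,\zeta).
$$
Here $f$ has support in a fixed compact set of $X$. Each of its derivatives in $X$
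is $O(R^{d})$, with $d$ independent of the order of the derivative. Since
$|Y(\zeta)|\ge cR$, repeated integration by parts in $X$ shows that the integral
over $\gr$ decays faster than any power of $R$. The cycle is conic, so the volume
of the face grows polynomially. Its contribution therefore tends to zero.

The faces $s=1$ and $s=0$ now give
$$
\int_\Gamma\Xi=\pm\int_{Ch(\F)}\Bigl(\int_{\gr}I(\alpha)\,\phi\Bigr).
$$
With (\ref{step}) and (\ref{overGamma}), this proves (\ref{mainequation}) up to a
sign depending only on $n$ and $m$. To find the sign, let $\R^m$ act trivially on
$M=\C P^n$, with $\F=\C_M$ and $E$ trivial. Both sides of (\ref{mainequation}) then
equal $\int\phi$, because the Todd genus of $\C P^n$ is $1$. This proves part 2.

\separate

For part 3 take $g_0=g$ in Section \ref{existence}. After shrinking $M'$ and $B$,
the set $Z$ is a finite disjoint union of graphs of holomorphic maps
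$X\mapsto x(X)$, one for each fixed point in $\supp\F$. The map $(a,p)$ is
transversal to $\Delta$. So (\ref{parametrix}) pulls back as an identity of
currents, and
$$
\Res_{(\rho_E,\beta_E)}\psi=\pm\sum_x\int_B
\frac{\tr(g\exp X\,|\,E_{x(X)})}{\det(1-(g\exp X)^{-1}\,|\,T_{x(X)}M)}\
\psi|_{z=x(X)} .
$$
On each graph, $c(\F)$ gives an element of $H^m_{B_\R}(B)$, that is, a multiple
$c_x\tau$ of the Thom class. By transversality, the Thom class of $\Delta_a$
restricts on $\{z=w\}$ to the Thom class of $Z$. Identity (\ref{lambda}) holds for
any $g_0$. Restricting it to $z=w$ and taking the trace gives
$c_x=\pm m_x(g,\F)$. As in the proof of Proposition \ref{trace}, $\tau$ converts
the integral over $B$ into the integral over $B_\R$ against $\phi$.

This proves part 3 up to a sign depending on $n$ and $m$. The sign is fixed by the
Atiyah-Bott formula for the constant sheaf on $\C P^n$, with
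$\mathbb Z\times\R^m$ acting through the powers of a generic diagonal matrix.
\qed

\section{The Gauss-Bonnet Theorem}

The Gauss-Bonnet formula of \cite{L1} concerns reductive groups whose maximal tori
have isolated fixed points. As in the classical case, it is the Riemann-Roch
formula for the de Rham complex.

\begin{cor}
Under Conditions \ref{conditions}, for every test density $\phi$ on $\gr$,
$$
\chi(M,\F)\int_{\gr}\phi=\frac1{(-2\pi i)^n}\int_{Ch(\F)}
\Bigl(\int_{\gr}e^{\mu(X)+\sigma}\wedge\det R_{TM}(X)\,\phi(X)\Bigr).
$$
\end{cor}

\pf
By (W4), the de Rham complex of $W(\F)$ computes $H^*(M,\F)$, on which the
identity component of $\G$ acts trivially. Filter this complex by holomorphic
degree. By additivity of the trace, the alternating sum of the characters for
$E=\bigwedge^pT^*M$ equals $\chi(M,\F)$ near the identity. On the other hand,
$$
\Td(M,X)\wedge\sum_p(-1)^p\ch({\textstyle\bigwedge^p}T^*M,X)=\det R_{TM}(X).
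$$
So Theorem \ref{main} gives the formula near $0$. The substitution
$(X,\zeta)\mapsto(X/t,t\zeta)$, $t>0$, preserves $Ch(\F)$ and the form
$I(\det R_{TM}(X))$. Hence both sides are homogeneous distributions of degree
zero, and they agree on all of $\gr$.
\qed

\section{Duistermaat-Heckman Measures as Limits of Characters}

Let $L$ be an equivariant holomorphic line bundle. Write
$R_L(X)=J_L(X)+\omega_L$, where $J_L:M\to\gc^*$ and $\omega_L$ is the curvature.
Following \cite{L1}, define the Duistermaat-Heckman measure of $Ch(\F)$ as the
image of the measure $(\omega_L+\sigma)^n/n!$ under $J_L+\mu$. Its Fourier
transform is the distribution
$$
\widehat{DH}(X)=\int_{Ch(\F)}e^{J_L(X)+\mu(X)}\,\frac{(\omega_L+\sigma)^n}{n!}
$$
on $\gr$. For compact groups such measures describe the asymptotic distribution
of weights \cite{H}. They have the corresponding meaning for every Lie group.

\begin{cor}
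Assume Conditions \ref{conditions}, and let $\Theta_k$ be the character attached
to $\F$ and $L^{\otimes k}$. Then, as distributions on $\gr$,
$$
\lim_{k\to\infty}k^{-n}\,\Theta_k\bigl(\exp(X/k)\bigr)
=\frac1{(-2\pi i)^n}\,\widehat{DH}(X).
$$
\end{cor}

\pf
The neighborhood in Theorem \ref{main} does not depend on the bundle. So on a
bounded subset of $\gr$ formula (\ref{mainequation}) applies at $X/k$ for all
large $k$. Substituting $k\zeta$ for $\zeta$ in the conic cycle, we obtain
$$
k^{-n}\Theta_k\bigl(\exp(X/k)\bigr)=\frac1{(-2\pi i)^n}\int_{Ch(\F)}
e^{\mu(X)+\sigma}\wedge e^{R_L(X)}\wedge
\det\frac{R_{TM}(X)/k}{1-e^{-R_{TM}(X)/k}} .
$$
The determinant tends to $1$ with all derivatives, uniformly on compact sets. After
integration against a test density, the integrand decays rapidly along $Ch(\F)$,
uniformly in $k$. So we may pass to the limit.
\qed

\end{document}
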